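\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\calS}{\mathcal S}
\newcommand{\calP}{\mathcal P}
\newcommand{\calO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}

\title{Halphen's problem for real curves and Mumford curves}
\author{Claude}
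\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all triples $(d,g,c)$ with $c\geq 1$ for which there is a smooth real curve in $\PP^3$ of degree $d$ and genus $g$ whose real locus has $c$ connected components. The only restrictions are Harnack's inequality $c\leq g+1$ and the existence of a smooth complex space curve of degree $d$ and genus $g$. In particular, every degree and genus that occurs over $\C$ occurs for a maximal real curve. For $g\geq 2$ the curve can be taken to be defined over $\Q$ and to be a Mumford curve at each prime of a given finite set. We construct the curves on toric surfaces and then deform these surfaces to general blow-ups of a quadric, on which the curves acquire an embedding of the required degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
By a \emph{space curve} over a field we mean a smooth, projective, geometrically connected curve in $\PP^3$. Halphen's problem asks for the degrees and genera of complex space curves. We call $(d,g)$ a \emph{Halphen pair} if there is a complex space curve of degree $d$ and genus $g$. The answer was stated by Halphen in 1882 and proved by Gruson and Peskine \cite{GP}; see also \cite{Hartshorne}. A pair of integers $(d,g)$ with $d\geq 1$ is a Halphen pair if and only if one of the following holds:
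\begin{enumerate}[label=(\alph*)]
\item\label{case_plane} $g=(d-1)(d-2)/2$;
\item\label{case_quadric} $d=a+b$ and $g=(a-1)(b-1)$ for some integers $a,b\geq 1$;
\item\label{case_main} $0\leq g\leq 1+d(d-3)/6$.
\end{enumerate}

\subsection{}
A real space curve $C$ has a third basic invariant, the number $c$ of connected components of $C(\R)$. The inequality of Harnack and Klein says that $c\leq g+1$, and $C$ is called \emph{maximal} if $c=g+1$. Harnack \cite{Harnack} constructed maximal plane curves of every degree. Hilbert \cite{Hilbert} constructed maximal space curves whose genus is the largest possible for a non-planar curve of their degree. Hilbert's curves lie on quadrics, so they leave open what happens in the main range \ref{case_main}.

\begin{question*}[Halphen's problem over $\R$]
For which triples $(d,g,c)$ with $c\geq 1$ is there a real space curve of degree $d$ and genus $g$ with $c$ real components? In particular, is every Halphen pair realized by a maximal curve?
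\end{question*}

Abstract real curves exist for all $c\leq g+1$, but they cannot simply be embedded. A general curve of genus $g$ has no nondegenerate embedding of degree $d$ in $\PP^3$ once $g>4(d-3)/3$, whereas the genus in \ref{case_main} can be quadratic in $d$. One has to control the real locus and a very special linear series at the same time.

\subsection{}
Our main result answers the question completely.

\begin{thm}\label{thm_real}
Let $d\geq 1$, $g\geq 0$ and $c\geq 1$ be integers. There is a real space curve of degree $d$ and genus $g$ whose real locus has exactly $c$ connected components if and only if $(d,g)$ is a Halphen pair and $c\leq g+1$.
\end{thm}

The $p$-adic counterparts of maximal curves are the curves with a Schottky uniformization \cite{Mumford}. We call a curve of genus at least two over $\Q_p$ a \emph{Mumford curve} if it has a stable model over $\Z_p$ whose special fiber is split degenerate. This means that the normalization of each component is $\PP^1_{\F_p}$, and that all nodes and their branches are rational over $\F_p$. The same construction solves Halphen's problem for these curves, and it does so at several places at once.

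\begin{thm}\label{thm_arith}
Let $(d,g)$ be a Halphen pair with $g\geq 2$, let $1\leq c\leq g+1$, and let $\Sigma$ be a finite set of primes. Then there is a space curve $C$ over $\Q$ of degree $d$ and genus $g$ such that
\begin{itemize}
\item $C(\R)$ has exactly $c$ connected components, and
\item $C_{\Q_p}$ is a Mumford curve for every $p\in\Sigma$.
\end{itemize}
\end{thm}

\subsection{}
The proof has three steps.
\begin{enumerate}[label=(\Roman*)]
\item In Section \ref{section_toric} we consider a nef and big line bundle $L$ on a toric surface. Its linear system contains real curves with any number of components between $1$ and $g+1$, as well as Mumford curves.
\item In Section \ref{section_deformation} we move these curves to the general fiber of a family of surfaces, where a second line bundle $H$ embeds them with degree $L\cdot H$. The two main cases are cubic surfaces and normalizations of quartics with a double line.
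\item In Section \ref{section_numerical} we show that the resulting numerical conditions can be met for all $g\leq d^{3/2}/\sqrt3-d+1$. Above this bound cubic surfaces suffice. The two ranges are put together in Section \ref{section_proofs}.
\end{enumerate}

The main point is that only $L$ has to be positive on the toric fiber. The bundle $H$ may fail to be nef there, since it is used only on the general fiber. This lets us adapt the toric fiber to the class of the curve, and that freedom is enough to reach every Halphen pair.

\subsection{}
After the work of Harnack and Hilbert, the number of real components of space curves of a given degree was studied by Pecker \cite{Pecker}. Real space curves of degree at most six were classified by Mikhalkin and Orevkov \cite{MO}. We know of no earlier result that prescribes the degree, the genus and the number of components throughout the range \ref{case_main}, or of one that treats Mumford curves in this range.

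Several ingredients are due to others. The two types of surfaces, and the use of sums of squares to adjust the genus, come from Gruson and Peskine \cite{GP}. Their curve classes on the quartic need not be nef on our toric fibers, so we choose different classes and vary the polarization. The material of Section \ref{section_toric} is known, and we include proofs for completeness. The rational curves used there are the genus zero case of Mikhalkin's simple Harnack curves \cite{Mikhalkin}, parametrized as by Kenyon and Okounkov \cite{KO} and Olarte \cite{Olarte}. We smooth their nodes by the method of Brusotti \cite{Brusotti}. The $p$-adic curves come from the usual toric degeneration attached to a triangulation, as in \cite{CC,Dokchitser}. Finally, specializing a del Pezzo surface to a surface with $(-2)$-curves is a familiar device in enumerative geometry; see for instance \cite{Vakil}.

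\section{Curves on toric surfaces}\label{section_toric}

In this section $S$ is a smooth projective split toric surface over $\Q$ with dense torus $T$. We write $N$ for the lattice of cocharacters of $T$, and $\chi^m$ for the character attached to an element $m$ of the dual lattice. Let $L$ be a nef and big line bundle on $S$. It corresponds to a two-dimensional lattice polygon $\Delta$, and the members of $|L|$ have arithmetic genus
\[
g=1+\tfrac12 L\cdot(L+K_S).
\]

List the primitive generators of the rays of the fan in cyclic order, repeating the generator that corresponds to a boundary divisor $D$ exactly $L\cdot D$ times. Call the resulting list $n_1,\dots,n_\nu$. Then $\sum n_i=0$. The partial sums $v_i=n_1+\dots+n_i$ are the boundary lattice points, in cyclic order, of a convex polygon obtained from $\Delta$ by a quarter turn and a translation.

We call a cyclic sequence of real numbers $(\rho_i)_{i\in\Z/\nu}$ \emph{unimodal} if, after a cyclic shift of the indices, there is a $j$ with $1\leq j\leq\nu$ such that
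\[
\rho_1>\dots>\rho_j\qquad\text{and}\qquad\rho_{j+1}<\dots<\rho_\nu .
\]
A continuous map from a circle to $[-\infty,\infty]$ that takes each value at most twice is strictly monotone on both arcs between its maximum and its minimum. Its values at $\nu$ cyclically ordered points, if finite, therefore form a unimodal sequence.

\begin{lem}\label{lem_unimodal}
If $(\rho_i)$ is unimodal, then $\sum_i\rho_in_i\neq0$.
\end{lem}

\begin{proof}
Shift the indices as in the definition, and put $\delta_i=\rho_i-\rho_{i+1}$. Then $\sum\delta_i=0$ and $\sum\rho_in_i=\sum\delta_iv_i$. Moreover $\delta_i>0$ for $1\leq i<j$, and $\delta_i<0$ for $j<i<\nu$.

By convexity there is a nonzero affine function $\lambda$ that vanishes at $v_j$ and $v_\nu$, is nonnegative at $v_1,\dots,v_{j-1}$, and is nonpositive at $v_{j+1},\dots,v_{\nu-1}$. If $j=\nu$, we take the equation of a supporting line at $v_\nu$. The points $v_i$ are not all on one line, so $\sum\delta_i\lambda(v_i)>0$. Since $\sum\delta_i=0$, it follows that $\sum\delta_iv_i\neq0$.
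\end{proof}

A real node of a real curve is \emph{solitary} if its two branches are complex conjugate.

\begin{prop}\label{prop_rational}
The linear system $|L|$ contains a geometrically integral real rational curve $R$ whose singular points are $g$ solitary nodes in $T$. The real locus of $R$ is the disjoint union of these nodes and one circle.
\end{prop}

\begin{proof}
Choose real numbers $a_1<\dots<a_\nu$ and define $\varphi\colon\PP^1\to S_\R$ by
\[
\varphi^*\chi^m=\prod_{i=1}^\nu(t-a_i)^{\langle m,n_i\rangle}.
\]
The complement of $\{a_1,\dots,a_\nu\}$ is mapped into $T$. At $a_i$ the map meets the boundary divisor of the ray through $n_i$ transversally, at a point of its open orbit. Hence $\varphi_*[\PP^1]$ and $L$ have the same intersection number with each boundary divisor, and $\varphi_*[\PP^1]\in|L|$.

An orientation-preserving real change of coordinate on $\PP^1$ that keeps the $a_i$ finite turns $\varphi$ into a translate of a map of the same form. In each of the following three checks we may thus assume that the parameters involved are finite.

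First, let $s,t\in\C\setminus\{a_1,\dots,a_\nu\}$ with $s\neq t$ and $s\neq\bar t$. The function $a\mapsto|s-a|^2/|t-a|^2$ on $\PP^1(\R)$ is a nonconstant rational function of degree at most two. So the numbers $\rho_i=\log|(s-a_i)/(t-a_i)|$ form a unimodal sequence. By Lemma \ref{lem_unimodal}, some character has different absolute values at $\varphi(s)$ and $\varphi(t)$. In particular $\varphi(s)\neq\varphi(t)$.

Second, the points $\varphi(a_i)$ are distinct. It is enough to consider $i\neq j$ with $n_i=n_j$. Let $m\neq0$ be orthogonal to $n_i$. Then
\[
\log\left|\frac{\chi^m(\varphi(a_i))}{\chi^m(\varphi(a_j))}\right|
=\sum_{l\,:\,n_l\neq n_i}\langle m,n_l\rangle\log\left|\frac{a_i-a_l}{a_j-a_l}\right|.
\]
The points $a_l$ in this sum lie on one of the two arcs of $\PP^1(\R)$ bounded by $a_i$ and $a_j$, and the logarithm is strictly monotone on that arc. The coefficients $\langle m,n_l\rangle$ add up to zero and change sign exactly once along the arc. Therefore the sum is nonzero.

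Third, in the invariant trivialization of the tangent bundle of $T$, the derivative of $\varphi$ at $t$ is
\[
w(t)=\sum_i\frac{n_i}{t-a_i}\in N\otimes\C .
\]
If $t$ is real, the sequence $1/(t-a_i)$ is increasing after a cyclic shift, so $w(t)\neq0$ by Lemma \ref{lem_unimodal}. Suppose that $t$ is not real, and let $\zeta\in\C^\times$. Then $a\mapsto\re\bigl(\zeta/(t-a)\bigr)$ is a nonconstant real rational function of degree at most two without real poles, so the lemma gives $\re(\zeta w(t))\neq0$. As $\zeta$ is arbitrary, $w(t)$ is not a complex multiple of a real vector. Thus $w(t)$ and $w(\bar t)=\overline{w(t)}$ are linearly independent.

We conclude that $\varphi$ is an immersion, that it identifies only pairs of conjugate points, and that the two branches are transverse at each such pair. Hence $\varphi$ is birational onto its image $R$, and all singular points of $R$ are solitary nodes in $T$. There are $g$ of them, because $R$ is rational of arithmetic genus $g$. The remaining real points form the circle $\varphi(\PP^1(\R))$.
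\end{proof}

\begin{prop}\label{prop_real}
For every $c$ with $1\leq c\leq g+1$, the linear system $|L|$ contains a smooth, geometrically connected real curve with exactly $c$ real components.
\end{prop}

\begin{proof}
Let $f$ be a real equation of the curve $R$ of Proposition \ref{prop_rational}. Since $H^0(S,K_S)=H^1(S,K_S)=0$, adjunction identifies the sections of $K_S+L$ with those of $\omega_R$. This space has dimension $g$. A section of $\omega_R$ that vanishes at all nodes gives a regular differential on $\PP^1$, so it is zero. Sections of $K_S+L$ can therefore take arbitrary values at the $g$ nodes. The same holds for real sections of $L$, as we see by multiplying with the section of $-K_S$ that defines the toric boundary.

Let $\sigma$ be a real section of $L$ that vanishes at no node. Near each node we can trivialize $L$ and choose real analytic coordinates so that $f=u^2+v^2$. For small $\varepsilon>0$, the curve $f+\varepsilon\sigma=0$ is smooth. Near the node it has one small oval if $\sigma$ is negative there, and no real point if $\sigma$ is positive there. The circle in $R(\R)$ persists. We choose $\sigma$ to be negative at exactly $c-1$ nodes. The resulting curve is geometrically connected because $L$ is nef and big.
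\end{proof}

\begin{prop}\label{prop_padic}
If $g\geq2$, then for every prime $p$ the linear system $|L|$ contains a Mumford curve over $\Q_p$.
\end{prop}

\begin{proof}
Choose generic, strictly convex integer heights $\eta(m)$ on the lattice points of $\Delta$. They induce a triangulation that uses all lattice points, and its triangles are unimodular by Pick's formula. They also define a projective toric scheme over $\Z_p$. Its generic fiber is the toric surface of $\Delta$. Its special fiber is a reduced union of projective planes, one for each triangle, glued along coordinate lines.

The polynomial $\sum_m p^{\eta(m)}\chi^m$ defines a relative Cartier divisor $\mathcal C$ in this scheme, and $\mathcal C$ cuts out the line $x_0+x_1+x_2=0$ on each plane. This line avoids the torus-fixed points and meets each coordinate line transversally at an $\F_p$-point. Along the open orbit of a double line, the toric scheme has the form $\{uv=p^a\}\times\mathbb G_m$ with $a\geq 1$. By transversality, $\mathcal C$ is \'etale over $\{uv=p^a\}$ there.

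So $\mathcal C$ is a semistable curve with smooth generic fiber and split degenerate special fiber. Contracting to the stable model preserves split degeneracy. Finally, the generic fiber avoids the fixed points of the toric surface of $\Delta$, so it is isomorphic to its preimage in $S$, which is a member of $|L|$.
\end{proof}

\section{Deformation of the toric surface}\label{section_deformation}

\begin{defn}\label{defn_model}
A \emph{toric model} for $(d,g)$ consists of a smooth projective family of surfaces $\pi\colon\calS\to B$ over a smooth $\Q$-rational variety $B$, a point $0\in B(\Q)$, and line bundles $L$ and $H$ on $\calS$, such that:
\begin{enumerate}
\item the fiber $S_0$ is a split toric surface, and $L_0$ is nef and big;
\item $L_0\cdot H_0=d$ and $L_0\cdot(L_0+K_{S_0})=2g-2$;
\item\label{cond_embed} for general $b\in B(\C)$, the system $|H_b|$ has no base points and embeds a general member of $|L_b|$.
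\end{enumerate}
\end{defn}

\begin{prop}\label{prop_deform}
Suppose that $(d,g)$ has a toric model. Let $1\leq c\leq g+1$, and let $\Sigma$ be a finite set of primes, which we take to be empty if $g\leq1$. Then there is a space curve over $\Q$ of degree $d$ and genus $g$ that has exactly $c$ real components and is a Mumford curve over $\Q_p$ for all $p\in\Sigma$.
\end{prop}

\begin{proof}
A nef line bundle on a complete toric variety has no higher cohomology \cite[Theorem 9.2.3]{CLS}. After shrinking $B$ around $0$, the sheaf $\pi_*L$ is therefore locally free and commutes with base change. The pairs $(b,C)$ with $C\in|L_b|$ form a projective bundle $\calP$ over $B$, so $\calP$ is a smooth $\Q$-rational variety.

Let $W\subseteq\calP$ be the open set of smooth, geometrically connected curves. It is nonempty by Proposition \ref{prop_real}. Over a dense open subset of $B$, the systems $|H_b|$ define a morphism from $\calS$ to a projective bundle. Being a closed immersion is an open condition on the fibers of a proper family. By \ref{cond_embed}, there is thus a dense open set $U\subseteq W$ such that $H$ is very ample on every curve parametrized by $U$.

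Let $\Omega_\infty\subseteq W(\R)$ be the set of curves with $c$ real components. It is open by Ehresmann's theorem. It is nonempty by Proposition \ref{prop_real}, applied to $S_0$.

For $p\in\Sigma$, let $\Omega_p\subseteq W(\Q_p)$ be the set of Mumford curves. It is nonempty by Proposition \ref{prop_padic}. To see that it is open, take $w\in\Omega_p$ and a $\Z_p$-basis of the tricanonical sections of the stable model of the corresponding curve. Extend this basis to a frame of the bundle of tricanonical sections on a Zariski neighborhood of $w$ in $W_{\Q_p}$. We obtain a morphism from this neighborhood to the Hilbert scheme of tricanonically embedded stable curves \cite[\S1]{DM}, and it sends $w$ to a $\Z_p$-point. All points sufficiently close to $w$ are sent to $\Z_p$-points with the same reduction. They therefore belong to $\Omega_p$.

Choose a dense open set $V\subseteq U$ that is isomorphic to an open subset of an affine space over $\Q$. Since $\calP$ is smooth and geometrically irreducible, each nonempty open set $\Omega_v$ contains points of $V$. Weak approximation gives a point of $V(\Q)$ that lies in $\Omega_v$ for all $v\in\Sigma\cup\{\infty\}$. The corresponding curve has genus $g$ and the required local properties, and $H$ embeds it with degree $d$ in a projective space over $\Q$. If this space has dimension greater than three, projection from a general rational center embeds the curve in $\PP^3$ with the same degree. Otherwise we include the space linearly in $\PP^3$.
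\end{proof}

It remains to find a toric model for each Halphen pair. In the simplest cases no deformation is needed.

\begin{ex}\label{ex_constant}
Take $B=\Spec\Q$.
\begin{enumerate}
\item The plane, with $L=\calO(d)$ and $H=\calO(1)$, gives a toric model for each pair of type \ref{case_plane}.
\item The surface $\PP^1\times\PP^1$, with $L=\calO(a,b)$ and $H=\calO(1,1)$, gives a toric model for each pair of type \ref{case_quadric}.
\item Every pair with $0\leq g\leq d-3$ has a toric model. Indeed, write $d=g+1-\epsilon+2h$ with $\epsilon\in\{0,1\}$ and $h\geq1+\epsilon$. Consider the Hirzebruch surface with fiber $F$ and a section $E$ of self-intersection $-\epsilon$. The class $L=2E+(g+1+\epsilon)F$ is nef and big of arithmetic genus $g$, and $H=E+hF$ is very ample with $L\cdot H=d$.
\end{enumerate}
\end{ex}

For the other pairs we use the family of iterated blow-ups of $\PP^1\times\PP^1$; compare \cite{Kleiman}. Put $\calS^{(0)}=\PP^1\times\PP^1$ and $B^{(0)}=\Spec\Q$. Inductively, let $B^{(r+1)}=\calS^{(r)}$, and let $\calS^{(r+1)}$ be the blow-up of the diagonal in $\calS^{(r)}\times_{B^{(r)}}\calS^{(r)}$. Then $\calS^{(r)}\to B^{(r)}$ is a smooth projective family over a smooth $\Q$-rational variety. Its fibers are all the surfaces obtained from $\PP^1\times\PP^1$ by $r$ successive blow-ups, where infinitely near points are allowed.

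We write $F$ and $G$ for the classes of the two rulings, and $E_1,\dots,E_r$ for the total transforms of the exceptional curves. These classes are defined on the whole family and form a basis of the Picard group of each fiber. We have
\[
F\cdot G=1,\qquad E_i^2=-1,\qquad -K=2F+2G-\sum E_i,
\]
and all other products of basis elements vanish. For $r=5$ the general fiber is a cubic surface, embedded by $|-K|$.

\begin{prop}\label{prop_cubic}
If a smooth complex cubic surface contains a smooth connected curve of degree $d$ and genus $g\geq1$, then $(d,g)$ has a toric model.
\end{prop}

\begin{proof}
Let $S_0$ be the smooth toric surface whose rays pass through the nine boundary lattice points of the triangle with vertices $(-1,-1)$, $(2,-1)$ and $(-1,2)$. Its fan refines that of $\PP^1\times\PP^1$, so it is the fiber of $\calS^{(5)}$ over a rational point. Three of its boundary curves are $(-1)$-curves, and the other six are $(-2)$-curves.

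Every smooth cubic surface is a blow-up of $\PP^1\times\PP^1$ at five points. We can thus regard the class of the given curve as an element $\beta\in\Pic S_0$. It satisfies
\begin{equation}\label{eq_beta}
-K\cdot\beta=d,\qquad\beta^2=2g-2+d>0,\qquad
\beta\cdot E\geq0\ \text{ whenever }E^2=K\cdot E=-1 .
\end{equation}
The last condition holds because the curve is nef on the cubic surface, where such classes $E$ are the classes of lines.

For each of the six $(-2)$-curves $D$, the reflection $\alpha\mapsto\alpha+(\alpha\cdot D)D$ is an isometry that fixes $K$, so it preserves the conditions \eqref{eq_beta}. These reflections generate a finite group, since $K^\perp$ is negative definite. Let $L$ be an element of the orbit of $\beta$ whose degree with respect to a fixed ample class on $S_0$ is minimal. Then $L\cdot D\geq0$ for all six curves, since otherwise a reflection would lower this degree. By \eqref{eq_beta}, the class $L$ is also nonnegative on the other three boundary curves. Hence $L$ is nef on $S_0$, and it is big because $L^2>0$. Together with $H=-K$ it gives a toric model.
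\end{proof}

For $r=8$ the general fiber is the normalization of a quartic with a double line, as in \cite{GP}. The next lemma shows that the double line causes no singularities on our curves.

\begin{lem}\label{lem_quartic}
Let $L$ be a line bundle on $\calS^{(8)}$ that is nef and big on a toric fiber $S_0$. Let $H=hF+2G-\sum E_i$ with $h\geq3$. Then condition \ref{cond_embed} of Definition \ref{defn_model} holds.
\end{lem}

\begin{proof}
Since $|F|$ has no base points, it is enough to treat $h=3$. Let $S$ be a general fiber. Eight general points of $\PP^1\times\PP^1$ lie on a unique curve of bidegree $(2,2)$, and this curve is smooth. So $|-K_S|$ consists of a single smooth curve $A$ of genus one. We have $H=A+F$, $A^2=0$ and $A\cdot F=2$. Every member of $|F|$ is a smooth rational curve or a union of two $(-1)$-curves.

As $H^1(S,F)=0$, the exact sequence
\[
0\longrightarrow\calO_S(F)\longrightarrow\calO_S(H)\longrightarrow\calO_A(H)\longrightarrow0
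\]
shows that $h^0(S,H)=4$ and that $|H|$ has no base points. Let $\psi\colon S\to\PP^3$ be the associated morphism. The pencil $A+|F|$ has base locus $A$. Hence $A$ is the preimage of a line, and $\psi|_A$ is the double cover of this line defined by $|\calO_A(H)|$.

On $S\setminus A$, the same pencil shows that the ruling $|F|$ factors through $\psi$. For a member $F_t$ of the ruling, the kernel of the restriction map $H^0(S,H)\to H^0(F_t,H)$ is $H^0(S,A)$, which has dimension one. The target has dimension three, so the map is onto, and $\psi$ embeds $F_t$ as a conic. It follows that $\psi$ is an injective immersion on $S\setminus A$. It is also an immersion at every point $x\in A$ at which $\psi|_A$ is unramified, because some member of $A+|F|$ is smooth at $x$ with tangent line $T_xA$.

Consequently $\psi$ embeds a curve $C\in|L|$, provided that $C\cap A$ is a divisor on $A$ that contains no fiber of $\psi|_A$ and none of its four ramification points. We claim that this holds for general $C$.

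Put $\nu=L\cdot A=-K\cdot L$. This is the lattice perimeter of the polygon of $L$ on $S_0$, so $\nu\geq3$. The Kawamata--Viehweg theorem gives $H^1(S_0,K+L)=0$. By semicontinuity $H^1(S,L-A)=0$, so $|L|$ cuts out a complete linear system of degree $\nu$ on $A$. This system has no base points and has dimension $\nu-1$. Its members that contain a fiber of $\psi|_A$ form a family of dimension at most $1+(\nu-3)=\nu-2$. This proves the claim.
\end{proof}

We can now state the numerical criterion that will be used for curves of small genus.

\begin{prop}\label{prop_numerical}
Suppose that $(r,h)=(5,2)$, or that $r=8$ and $h\geq3$. Let $k\geq2$, $e\geq0$ and $m_1,\dots,m_r\geq0$ be integers. Let $I\sqcup J$ be a partition of $\{1,\dots,r\}$ into two nonempty sets, and put $\theta=\sum_{I}m_i-\sum_{J}m_i$. Assume that
\begin{equation}\label{eq_conditions}
\max_{i\in I}m_i+\max_{i\in J}m_i\leq k,\qquad|\theta|\leq e,\qquad\theta\equiv e\pmod2 .
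\end{equation}
Put
\begin{equation}\label{eq_dg}
d=e+hk,\qquad g=\frac{(k-1)(e-2)}2+\sum_{i=1}^r\frac{m_i(k-m_i)}2 .
\end{equation}
If $g\geq0$, then $(d,g)$ has a toric model.
\end{prop}

\begin{proof}
Renumber so that $I=\{1,\dots,s\}$, with $m_1\geq\dots\geq m_s$ and $m_{s+1}\geq\dots\geq m_r$. The number $n=(e+\sum m_i)/2$ is an integer. On $\calS^{(r)}$ we set
\[
L=nF+kG-\sum m_iE_i,\qquad H=hF+2G-\sum E_i .
\]
Then $L\cdot H=2n+hk-\sum m_i=d$, and $L$ has arithmetic genus
\[
(n-1)(k-1)-\sum\frac{m_i(m_i-1)}2=g .
\]

Let $F_0,F_\infty\in|F|$ and $G_0,G_\infty\in|G|$ be the boundary curves of $\PP^1\times\PP^1$. Blow up the point $F_\infty\cap G_0$. Then keep blowing up the point where the last exceptional curve meets the strict transform of $G_0$, until $s$ blow-ups have been made. In the same way, make $r-s$ blow-ups along $G_\infty$, starting at $F_\infty\cap G_\infty$. All centers are torus-fixed, so the result is a split toric fiber $S_0$ of $\calS^{(r)}$. Its boundary curves have the classes
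\[
F,\quad F-E_1-E_{s+1},\quad G-\sum_{I}E_i,\quad G-\sum_{J}E_i,\quad E_s,\quad E_r,\quad E_i-E_{i+1}\ \ (i\neq s,r).
\]
The degrees of $L$ on these curves are
\[
k,\quad k-m_1-m_{s+1},\quad\frac{e-\theta}2,\quad\frac{e+\theta}2,\quad m_s,\quad m_r,\quad m_i-m_{i+1}.
\]
They are nonnegative, so $L$ is nef on $S_0$. It is big because $L^2=2g-2+e+2k>0$. Condition \ref{cond_embed} holds for $r=5$ because $H=-K$ is very ample on the general fiber, and for $r=8$ by Lemma \ref{lem_quartic}.
\end{proof}

When we apply the proposition, we write the multiplicities as $(\,m_i,\ i\in I\mid m_i,\ i\in J\,)$ and omit zeros.

\begin{ex}
Take $r=8$, $h=3$, $k=6$, $e=2$, and multiplicities $(3,3,3,1\mid3,3,3,1)$. Then $(d,g)=(20,32)$, so there is a real space curve of degree $20$ and genus $32$ with $33$ components. In this example $H$ has degree $-1$ on the strict transforms of $G_0$ and $G_\infty$, so it is not nef on the toric fiber.
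\end{ex}

\section{The degree and the genus}\label{section_numerical}

Put
\[
\gamma(d)=\frac{d^{3/2}}{\sqrt3}-d+1 .
\]
The aim of this section is the following statement.

\begin{prop}\label{prop_low}
Every pair $(d,g)$ with $d\geq1$ and $0\leq g\leq\gamma(d)$ has a toric model.
\end{prop}

We first treat some pairs by hand, and then give the general construction.

\begin{lem}\label{lem_table}
A toric model exists if $d\geq10$ and $2d-14\leq g\leq2d-9$. It also exists for the pairs $(8,6)$, $(9,7)$ and $(25,33)$.
\end{lem}

\begin{proof}
We apply Proposition \ref{prop_numerical} with $(r,h)=(5,2)$. For the first claim take $k=5$ and $e=d-10$. Then \eqref{eq_dg} reads $g=2d-24+\mu$, where $\mu=\sum m_i(5-m_i)/2$. So we need the values $10\leq\mu\leq15$. The following multiplicities provide them and satisfy \eqref{eq_conditions}.
\[
\begin{array}{c|c|c}
\mu & e\text{ even},\ \theta=0 & e\text{ odd},\ \theta=1\\ \hline
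10 & (2,1\mid2,1) & (3,1\mid2,1)\\
11 & (3,1\mid2,2) & (2,2\mid2,1)\\
12 & (2,2\mid2,2) & (3,2\mid2,2)\\
13 & (2,1,1\mid2,2) & (3,1,1\mid2,2)\\
14 & (3,2\mid2,2,1) & (2,2,1\mid2,2)\\
15 & (3,3\mid2,2,2) & (2,2,2\mid3,2)
\end{array}
\]
The three remaining pairs are obtained as follows.
\[
\begin{array}{c|c|c|c}
(d,g) & k & e & \text{multiplicities}\\ \hline
(8,6) & 4 & 0 & (2,1,1\mid2,2)\\
(9,7) & 4 & 1 & (2,1,1\mid2,1)\\
(25,33) & 5 & 15 & (3\mid1,1)
\end{array}
\]
In each case \eqref{eq_conditions} and \eqref{eq_dg} hold by inspection.
\end{proof}

For an integer $k$, put
\[
\Phi_d(k)=1+\frac{(k-1)(d-k)}2 .
\]

\begin{lem}\label{lem_general}
Let $\kappa\geq4$ be an even integer. If $d\geq7\kappa/2-1$ and $d-2\leq g\leq\Phi_d(\kappa)$, then $(d,g)$ has a toric model.
\end{lem}

\begin{proof}
By Lemma \ref{lem_table} we may assume that $(d,g)\neq(25,33)$. Let $k=2\ell$ be the least even integer with $k\geq4$ and $g\leq\Phi_d(k)$, so that $k\leq\kappa$. For $h\geq3$ put
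\[
g_h=\frac{(k-1)(d-hk-2)}2+k^2 .
\]
Then $g_3=\Phi_d(k)$ and $g_h-g_{h+1}=k(k-1)/2$. Let $h$ be the largest integer with $g_h\geq g$, and put $e=d-hk$.

We claim that
\begin{equation}\label{eq_e}
e\geq\ell-1 .
\end{equation}
If $h=3$, this follows from $d\geq7k/2-1$. Suppose that $h\geq4$. The inequalities $g\leq g_4$ and $g\leq g_h$ give
\begin{equation}\label{eq_two}
g\leq\Phi_d(k)-\frac{k(k-1)}2,\qquad e\geq2+\frac{2(g-k^2)}{k-1}.
\end{equation}

If $k=4$, the first inequality gives $d-2\leq g\leq(3d-22)/2$. Hence $d\geq18$ and $g\geq16$, and the second inequality gives $e\geq2$.

If $k\geq6$, then $g>\Phi_d(k-2)$ by the choice of $k$. Since $\Phi_d(k)-\Phi_d(k-2)=d-2k+3$, the first inequality of \eqref{eq_two} gives
\begin{equation}\label{eq_dlarge}
d-2k+3>\frac{k(k-1)}2 .
\end{equation}
For $k=6$ this says that $d\geq25$, and we also have $g>(3d-10)/2$. As $(25,33)$ is excluded, it follows that $g\geq34$. Then \eqref{eq_two} gives $e\geq6/5$, so $e\geq2$. For $k\geq8$, inequality \eqref{eq_dlarge} gives $d-k+2>(k+2)(k-1)/2$, and therefore
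\[
g>\Phi_d(k-2)>1+\frac{(k-3)(k+2)(k-1)}4 .
\]
Substituting in \eqref{eq_two}, we get $e>(k-6)(k+1)/2>\ell$. This proves \eqref{eq_e}.

Now consider the integer $q=2(g_h-g)$. Since $k-1$ is odd, we have $q\equiv e\pmod 2$. By the choice of $h$ we have $0\leq q<k(k-1)<4\ell^2$. Subtract $\ell^2$ from $q$ at most three times, so that the remainder lies in $[0,\ell^2)$, and write the remainder as a sum of four squares. After adding zeros, we obtain
\[
q=u_1^2+\dots+u_8^2,\qquad0\leq u_1\leq\dots\leq u_8\leq\ell .
\]
Put $m_i=\ell-u_i$. Then $\sum m_i(k-m_i)/2=k^2-q/2$, so \eqref{eq_dg} gives the required degree and genus.

Let $I$ be the set of odd indices and $J$ the set of even indices. Since $\ell\geq m_1\geq\dots\geq m_8\geq0$, the first condition of \eqref{eq_conditions} holds, and $0\leq\theta\leq\ell$. Moreover
\[
\theta\equiv\sum u_i\equiv q\equiv e\pmod2 .
\]
By \eqref{eq_e} we have $\theta\leq e+1$, and the congruence improves this to $\theta\leq e$. Proposition \ref{prop_numerical}, with $r=8$, now gives a toric model.
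\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_low}]
By Example \ref{ex_constant} we may assume that $d-2\leq g\leq\gamma(d)$. We distinguish four ranges of degrees.

Suppose that $d\leq9$. For $d=1,\dots,9$ the values of $\lfloor\gamma(d)\rfloor$ are $0,0,1,1,2,3,4,6,7$. So the pairs to be considered are $(1,0)$, $(2,0)$, $(3,1)$, $(8,6)$ and $(9,7)$. The first three are of type \ref{case_plane}, and the last two are covered by Lemma \ref{lem_table}.

Suppose that $10\leq d\leq19$. The inequality $\gamma(d)<2d-8$ is equivalent to $d^3<27(d-3)^2$. It holds for $d=10$ and $d=19$, and hence in between, because $\gamma$ is convex. Thus $g\leq2d-9$. If $g\geq2d-14$, we use Lemma \ref{lem_table}. Otherwise $d-2\leq g\leq2d-15$. Then $d\geq13$ and $g\leq(3d-10)/2=\Phi_d(4)$, so Lemma \ref{lem_general} applies with $\kappa=4$.

For $20\leq d\leq26$, the following table shows that Lemma \ref{lem_general} applies with $\kappa=6$.
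\[
\begin{array}{c|ccccccc}
d & 20&21&22&23&24&25&26\\ \hline
\lfloor\gamma(d)\rfloor & 32&35&38&41&44&48&51\\
\lfloor\Phi_d(6)\rfloor & 36&38&41&43&46&48&51
\end{array}
\]

Finally, suppose that $d\geq27$. Let $\kappa$ be the largest even integer with $7\kappa/2-1\leq d$. Then $\kappa\geq8$ and $3\kappa\leq d\leq7\kappa/2+5$. Hence $3d\leq21\kappa/2+15\leq(\kappa+2)^2$, and
\[
\gamma(d)-1=d\left(\frac{\sqrt{3d}}3-1\right)\leq\frac{d(\kappa-1)}3\leq\frac{(\kappa-1)(d-\kappa)}2=\Phi_d(\kappa)-1 .
\]
So Lemma \ref{lem_general} applies in this range as well.
\end{proof}

\section{Proofs of Theorems \ref{thm_real} and \ref{thm_arith}}\label{section_proofs}

Besides the list of Halphen pairs, we need the following existence theorem for complex curves.

\begin{thm}[Gruson--Peskine \cite{GP}; see also \cite{Hartshorne}]\label{thm_GP}
Let $d\geq1$ and $g$ be integers with
\[
\frac{d^{3/2}}{\sqrt3}-d+1<g\leq1+\frac{d(d-3)}6 .
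\]
Then there is a smooth connected curve of degree $d$ and genus $g$ on a smooth complex cubic surface.
\end{thm}

\begin{prop}\label{prop_all}
Every Halphen pair has a toric model.
\end{prop}

\begin{proof}
Pairs of types \ref{case_plane} and \ref{case_quadric} are covered by Example \ref{ex_constant}. Let $(d,g)$ be of type \ref{case_main}. If $g\leq\gamma(d)$, we use Proposition \ref{prop_low}. If $g>\gamma(d)$, then $g\geq1$ because $\gamma(d)>0$. In that case Theorem \ref{thm_GP} and Proposition \ref{prop_cubic} give a toric model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_real}]
The complexification of a real space curve is a complex space curve of the same degree and genus. Together with the inequality of Harnack and Klein, this shows that the conditions are necessary. They are sufficient by Proposition \ref{prop_all} and Proposition \ref{prop_deform}, applied with $\Sigma=\emptyset$.
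\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_arith}]
Apply Proposition \ref{prop_deform} to the toric model given by Proposition \ref{prop_all}.
\end{proof}

\begin{rem}
The theorems concern the numerical invariants of space curves. We do not claim that every irreducible component of the Hilbert scheme of smooth curves contains a maximal curve or a Mumford curve, and we do not prescribe whether $C(\R)$ disconnects $C(\C)$. The hypothesis $c\geq1$ cannot be dropped, since a real curve of odd degree always has real points. Curves of even degree without real points are not treated here.
\end{rem}

\end{document}
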